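\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\Pf}{\mathrm P}
\newcommand{\Ho}{\mathrm H}
\newcommand{\one}{\mathbf 1}
\newcommand{\ph}{\varphi}
\newcommand{\ep}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\HypDim}{\operatorname{HypDim}}
\newcommand{\edim}{\operatorname{edim}_{\mathrm{hyp}}}

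\begin{document}

\title[Thermodynamic formalism for all hyperbolic functions]{Thermodynamic formalism for all hyperbolic transcendental entire and meromorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37F10; Secondary 37D35, 37F35, 30D05}

\begin{abstract}
We establish the thermodynamic formalism of geometric potentials for every hyperbolic transcendental entire or meromorphic function, with no assumption on its order, its tracts or its poles. A conformal measure, a unique equilibrium state and a spectral gap exist for every exponent $t$ above the parameter $\Theta\le 2$ at which the pressure becomes finite. Below $\Theta$ there is no conformal measure. For entire functions, $\Theta$ is the eventual hyperbolic dimension. In stable families, the hyperbolic dimension is real analytic wherever it exceeds $\Theta$.

The range $t>\Theta$ is optimal. We construct entire functions of order one with a single tract for which the formalism fails at $t=\Theta$, although the pressure is finite there. For these functions the classical transfer operator diverges for all $t$, and $\Theta$ is larger than the threshold given by the integral means spectrum.
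\end{abstract}

\maketitle

\section{Introduction}

Let $f:\C\to\hat\C$ be a transcendental meromorphic function, possibly entire. Its singular set $S(f)$ is the closure of the set of its finite critical and asymptotic values. The function is \emph{hyperbolic} if the closure of the forward orbit of $S(f)$ is a compact subset of the Fatou set. For hyperbolic rational maps, the ergodic theory of the potentials $-t\log|f'|$ is classical. This paper provides its counterpart for all hyperbolic transcendental functions.

The difficulty lies in the transfer operator. In the metric $|dz|/|z|$ it reads
\begin{equation}\label{L}
\cL_tu(w)=\sum_{f(z)=w}|f'(z)|_1^{-t}u(z),\qquad |f'(z)|_1=\frac{|zf'(z)|}{|f(z)|}.
\end{equation}
The series is infinite and the Julia set is unbounded. Tangent, exponential and related maps were treated in \cite{Ba,KU,UZ03,UZ04}. Mayer and Urba\'nski \cite{MU08,MU10} then covered functions of finite order with balanced growth, using metrics $|z|^{-\tau}|dz|$. A further class of meromorphic functions is studied in \cite{Na}.

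The closest predecessor of our work is \cite{MU20}. There, Mayer and Urba\'nski consider a class $\cD$ of disjoint type entire functions with finitely many tracts. The integral means of the tracts define a convex function $b_\infty$, whose first zero is denoted by $\Theta_f$. Their main theorem assumes \emph{negative spectrum}, that is, $b_\infty<0$ on $(\Theta_f,\infty)$, and gives the thermodynamic formalism for $t>\Theta_f$. Their method applies more generally beyond the exponent of convergence of $\cL_t\one$, which is the vanishing exponent of DeZotti and Rempe-Gillen \cite{DR}. All these results start from an explicit metric, or a quotient, in which the transfer operator is bounded.

Less has been known for arbitrary hyperbolic functions. Bara\'nski, Karpi\'nska and Zdunik \cite{BKZ12} proved that the pressure
\[
\Pf(t)=\lim_{n\to\infty}\frac1n\log\sum_{f^n(z)=w}|(f^n)'(z)|_{\rm sph}^{-t}\in(-\infty,+\infty],\qquad t>0,
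\]
exists, that $\Pf(2)\le0$, and that Bowen's formula holds. In \cite{BKZ18} they constructed a conformal measure when $\Pf(t)=0$, which may however live on the escaping set. Put
\[
\Theta=\Theta(f):=\inf\{t>0:\Pf(t)<\infty\}\in[0,2].
\]
This number is called $\Theta_{\rm sph}$ in the survey \cite{MUs}. Our main result is that finiteness of the pressure is the only obstruction to the formalism, except at $\Theta$ itself.

\begin{thm}\label{A}
Let $f$ be a hyperbolic transcendental entire or meromorphic function.
\begin{itemize}
\item[-] For every $t>\Theta$ there is, up to a constant factor, exactly one conformal measure of exponent $t$ that charges the radial Julia set. It is equivalent to the unique equilibrium state of $-t\log|f'|_1$. The operator $\cL_t$ has a spectral gap on a weighted H\"older space, correlations decay exponentially, and the Central Limit Theorem holds. The pressure is real analytic on $(\Theta,\infty)$.
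\item[-] For $0<t<\Theta$ there is no conformal measure of exponent $t$, and there is no continuous conformal metric in which the transfer operator is bounded.
\end{itemize}
\end{thm}

Precise statements are in Section~\ref{S4}. For entire functions, $\Theta$ has a geometric meaning. Recall that the hyperbolic dimension $\HypDim(f)$ is the supremum of the Hausdorff dimensions of the hyperbolic sets of $f$, that is, of its compact, forward invariant, expanding sets. The \emph{eventual hyperbolic dimension} $\edim(f)$ of \cite{DR} is the limit, as $R\to\infty$, of the same supremum taken over the hyperbolic sets contained in $\{|z|\ge R\}$.

\begin{thm}\label{B}
If $f$ is hyperbolic and entire, then $\Theta=\edim(f)$. If $f\in\cD$, then $\Theta_f\le\Theta$, with equality when $f$ has negative spectrum.
\end{thm}

So for functions with negative spectrum we recover the range of \cite{MU20}. The next result shows that the main theorem of \cite{MU20} becomes false if that hypothesis is simply deleted: both the threshold and the function space have to change. It also shows that Theorem~\ref{A} does not extend to all $t$ with $\Pf(t)<\infty$.

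\begin{thm}\label{C}
For every $\vartheta\in[1,2)$ there is an entire function $f\in\cD$ of order one, with a single tract, such that
\[
\Theta_f=1,\qquad \Theta=\vartheta,\qquad \cL_t\one\equiv+\infty\quad\text{for all }t>0 .
\]
If $\vartheta>1$, one can arrange in addition that $\Pf(\Theta)=0$, that there is no equilibrium state for $t=\Theta$, and that no conformal measure of exponent $\Theta$ charges the radial Julia set.
\end{thm}

This differs from the examples of Mayer and Zdunik \cite{MZ}, in which $\cL_\Theta\one$ converges and $\Pf(\Theta)<0$. At $t=\Theta$, the existence of a conformal measure on the radial Julia set is decided by the divergence of a series (Proposition~\ref{conf}).

Finally, we apply the spectral gap to the dependence of the dimension on parameters. Stable families are defined in Section~\ref{S6}.

\begin{thm}\label{D}
In a stable holomorphic family $(f_\lambda)$ of hyperbolic functions, the set $\{\lambda:\HypDim(f_\lambda)>\Theta(f_\lambda)\}$ is open, and $\HypDim(f_\lambda)$ is real analytic on it.
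\end{thm}

Earlier results of this kind concern special families \cite{UZ04,MU08,MU20} or assume the strong regularity of an induced iterated function system \cite{SU}. Analyticity can fail in a hyperbolic family \cite{MZ}, so the restriction on $\lambda$ cannot be dropped.

The idea behind Theorem~\ref{A} is to let the dynamics produce the metric. If $\Pf(s)<\infty$, a Poincar\'e series gives a weight $V$ with $\cL_sV\le CV$. The Eremenko--Lyubich estimate turns any increase of the exponent into decay: for $t>s$, the ratio $\cL_tV/V$ tends to zero at infinity. This is enough for quasi-compactness. For $V=\one$, trading part of the exponent for decay goes back to \cite{MU20,DR}. Weighted norms of this kind are standard for Markov chains \cite{MT}, and the mechanism is analogous to strong positive recurrence of countable Markov shifts \cite{CS}.

\section{The Setting}\label{S2}

Throughout, $f$ is hyperbolic and $\J\subset\C$ is its Julia set, without the point at infinity. It is closed and unbounded. The radial Julia set $\J_r$ consists of those $z\in\J$ whose iterates are all finite and satisfy $\liminf|f^n(z)|<\infty$. We write $\D_R=\{|z|<R\}$ and $\cH=\{\re\zeta>0\}$. The notation $A\preceq B$ means $A\le CB$ with a constant $C$ independent of the running variables, and $A\asymp B$ means $A\preceq B\preceq A$.

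\subsection{Distortion and expansion}
After a translation, we can fix a compact subset $\K$ of the Fatou set and a number $R_0\ge1$ such that
\[
S(f)\cup\{0\}\cup f(\K)\subset\K\subset\D_{R_0}.
\]
Let $d$ be the distance defined by $|dz|/|z|$, and let $B(w,r)$ denote its balls. H\"older continuity always refers to $d$. Fix $\delta\in(0,1)$ such that $B(w,2\delta)\cap\K=\emptyset$ for all $w\in\J$.

On any ball $B(w,2\delta)$ disjoint from $\K$, every branch $g$ of every $f^{-n}$ is defined, univalent and omits $0$. The image of $\log g$ therefore contains no disk of radius larger than $\pi$. Koebe's theorems give $C_0\ge2$, depending only on $\delta$, such that for $w'\in B(w,\delta)$,
\begin{equation}\label{koebe}
\begin{gathered}
|g'(w)|_1\le C_0,\qquad \Big|\log\frac{|g'(w')|_1}{|g'(w)|_1}\Big|\le C_0\,d(w,w'),\\
d(g(w),g(w'))\le C_0|g'(w)|_1\,d(w,w').
\end{gathered}
\end{equation}
Put $\delta_1=\delta/C_0^2$, so that $g(B(w,\delta_1))\subset B(g(w),\delta)$.

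Continuation along a path in $\C\setminus\K$ gives a bijection between the $n$-th preimages of its endpoints. By \eqref{koebe}, this bijection moves points by a bounded distance and changes $|(f^n)'|_1$ by a bounded factor, with bounds independent of $n$.

Picard exceptional values are asymptotic values, so none lies in $\J$. Hence $f$ has the usual blow-up property (see \cite{Be}): if an open set $U$ meets $\J$ and $E\subset\J$ is compact, then
\begin{equation}\label{blow}
E\subset f^n\big(U\cap f^{-n}(\J)\big)\quad\text{for all large }n .
\end{equation}
The next lemma is due to Eremenko and Lyubich \cite{EL} and to Rippon and Stallard \cite{RS}. We include a short proof.

\begin{lem}\label{exp}
{\rm(a)} If $R_0<|f(z)|<\infty$, then $|f'(z)|_1\ge\frac1{2\pi}\log(|f(z)|/R_0)$. If $f$ is entire, the same holds for every iterate of $f$.

{\rm(b)} There is $\kappa>1$ such that $|(f^n)'|_1\succeq\kappa^n$ on $f^{-n}(\J)$.
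\end{lem}

\begin{proof}
(a) The component $U$ of $f^{-1}(\hat\C\setminus\overline\D_{R_0})$ containing $z$ is a logarithmic tract or a topological disk around a pole. So it is simply connected, and it omits $0$. The domain $\log U$ contains no disk of radius larger than $\pi$, so its hyperbolic density is at least $1/2\pi$. Apply the Schwarz--Pick lemma to $\log\circ f^{-1}\circ\exp:\{\re\xi>\log R_0\}\to\log U$. For entire $f$ the argument applies to $f^n$, because $S(f^n)\cup\{f^n(0)\}\subset\K$.

(b) It suffices to find $N$ such that $|(f^N)'|_1\ge2$ on $f^{-N}(\J)$. Choose $R$ with $\log(R/R_0)\ge4\pi C_0^2$. If $|f^j(z)|>R$ for some $1\le j\le N$, the inequality follows from (a) and \eqref{koebe}. It remains to see that $|(f^n)'(\zeta)|_1\to\infty$, uniformly over $\zeta\in\J$ with $|\zeta|,|f^n(\zeta)|\le R$. Otherwise, by Koebe's $\frac14$-theorem, infinitely many iterates would map a fixed neighborhood of a point of $\J$ into $\D_{e^2R}$. This contradicts \eqref{blow}.
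\end{proof}

Write $\ell=\log|f'|_1$. By \eqref{koebe} and Lemma~\ref{exp}(a),
\begin{equation}\label{EL}
e^{\ell(z)}=|f'(z)|_1\succeq\log(2+|f(z)|),\qquad z\in f^{-1}(\J).
\end{equation}

\subsection{Pressure}
Formula \eqref{L} makes sense, with values in $[0,\infty]$, for every $u\ge0$. Put
\[
Z_n(t,w)=\cL_t^n(|\cdot|^{-t})(w).
\]
For fixed $w\in\J$, this is comparable to the spherical sum that defines $\Pf(t)$. We use the following result.

\begin{thm}[{\cite[Theorem B]{BKZ12}}]\label{BKZ}
For $t>0$, the limit $\Pf(t)=\lim\frac1n\log Z_n(t,w)$ exists and does not depend on $w\in\J$. It is the supremum, over all transitive isolated conformal repellers $X\subset\J$, of
\[
\lim_{n\to\infty}\frac1n\log\sum_{z\in X\cap f^{-n}(w)}|(f^n)'(z)|^{-t},\qquad w\in X .
\]
The function $\Pf$ is non-increasing, it is convex where it is finite, and $\Pf(2)\le0$. Moreover, $\HypDim(f)=\inf\{t>0:\Pf(t)\le0\}$.
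\end{thm}

A \emph{test function} is a bounded Borel function $v\ge0$ on $\J$, with bounded support, whose infimum on some non-empty open subset of $\J$ is positive.

\begin{lem}\label{harnack}
Let $t>0$, let $u,v$ be test functions, and let $E\subset\J$ be compact. There is $N$ such that
\[
\cL_t^nu(w)\preceq\cL_t^{n+N}v(w'),\qquad n\ge0,\quad w,w'\in E .
\]
Moreover, $\Pf(t)=\lim\frac1n\log\cL_t^nv(w)$ for every $w\in\J$.
\end{lem}

\begin{proof}
Let $E'$ be the set of points of $\J$ within distance $C_0^2$ of the support of $u$. By \eqref{koebe}, $\cL_t^nu(w)\preceq\cL_t^n\one_{E'}(w'')$ whenever $w,w''\in\J$ and $d(w,w'')<\delta$. By \eqref{blow} and compactness, $\cL_t^{N_1}v\succeq\one_{E'}$ for some $N_1$. For the same reason there is $N_2$ such that, for all $w,w'\in E$, some $w''\in f^{-N_2}(w')$ satisfies $d(w,w'')<\delta$ and $|(f^{N_2})'(w'')|_1\preceq1$. This proves the inequality with $N=N_1+N_2$.

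Since $v\preceq|\cdot|^{-t}$, the upper growth rate of $\cL_t^nv(w)$ is at most $\Pf(t)$. Taking $u\ge\one_X$ shows that the lower growth rate is at least the pressure of any repeller $X$. Theorem~\ref{BKZ} completes the proof.
\end{proof}

\section{Transfer operator}\label{S3}

\begin{dfn}
An \emph{$s$-gauge} is a function $V:\J\to(0,\infty)$ such that
\begin{enumerate}
\item $|\log V(w)-\log V(w')|\preceq d(w,w')$ whenever $d(w,w')<\delta$;
\item $|w|^{-s}\preceq V(w)\preceq1$;
\item $\cL_sV\preceq V$.
\end{enumerate}
\end{dfn}

The transfer operator of exponent $t$ in the metric $V^{1/t}|dz|/|z|$ is $u\mapsto V^{-1}\cL_t(Vu)$. So choosing a gauge amounts to choosing a metric. The situation of \cite{MU20} is the one in which $\one$ is a gauge.

\begin{prop}\label{gauge}
If $\Pf(s)<\infty$, then an $s$-gauge exists. Conversely, if $\cL_sV\preceq V$ for some positive continuous function $V$ on $\J$, then $\Pf(s)<\infty$.
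\end{prop}

\begin{proof}
The converse follows from Lemma~\ref{harnack}, since every test function is $\preceq V$.

Assume $\Pf(s)<\infty$. By \eqref{koebe} and \eqref{blow}, for $w\in\J$ and all large $k$ we have $Z_{n+k}(s,w)\ge c_kZ_n(s,w)$ with $c_k>0$. Hence every $Z_n(s,w)$ is finite. Fix $\gamma>e^{\Pf(s)}$ and put
\[
V(w)=\sum_{n\ge0}\gamma^{-n}Z_n(s,w).
\]
Then $|w|^{-s}\le V(w)<\infty$ and $\cL_sV\le\gamma V$. By \eqref{koebe}, all the terms $|g'(w)|_1^s|g(w)|^{-s}$ satisfy (1) with the same constant, and hence so does $V$.

It remains to bound $V$ near infinity. Take $w_0\in\J$ with $R=|w_0|>e^2R_0$. By \eqref{koebe}, $Z_n(s,w)\le CZ_n(s,w_0)$ on the circle $|w|=R$, with $C$ independent of $n$. On the half-plane $\re\xi>\log R_0$ we have
\[
Z_n(s,e^\xi)=\sum_j\big|\Phi_j'(\xi)e^{-\Phi_j(\xi)}\big|^s,
\]
where the $e^{\Phi_j}$ are the branches of $f^{-n}\circ\exp$. Each term is subharmonic. It is bounded on $\re\xi\ge\log R$, because $|\Phi_j'|\le C_0$ there and $f^n$ maps a neighborhood of $0$ into $\D_{R_0}$. The maximum principle for bounded subharmonic functions, applied to partial sums, gives $Z_n(s,w)\le CZ_n(s,w_0)$ for all $|w|\ge R$. Thus $V$ is bounded.
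\end{proof}

Now let $t>\Theta$. Fix $s\in(\Theta,t)$, an $s$-gauge $V$ and $\alpha\in(0,1]$. Condition (3) and \eqref{EL} give the key estimate
\begin{equation}\label{key}
\cL_tV(w)\preceq\frac{V(w)}{\big(\log(2+|w|)\big)^{t-s}},\qquad w\in\J .
\end{equation}
Let $\Ho_\alpha(V)$ be the Banach space of functions $u:\J\to\C$ for which $\|u\|=|u|_V+[u]$ is finite, where
\[
|u|_V=\sup\frac{|u|}{V},\qquad [u]=\sup_{0<d(w,w')<\delta}\frac{|u(w)-u(w')|}{V(w)\,d(w,w')^\alpha}.
\]
It contains $V$, $|\cdot|^{-t}$ and all Lipschitz functions with compact support. Replacing $\delta$ by a smaller number gives an equivalent norm.

We use Hennion's theorem \cite{He}, \cite[Chapter XIV]{HH} in the following form. Let $L$ be an operator on a Banach space which is bounded both for its norm $\|\cdot\|$ and for a weaker norm $|\cdot|$. Suppose that the image of the unit ball is totally bounded for $|\cdot|$, and that $\|L^nu\|\le r_n\|u\|+R_n|u|$ for all $n$. Then the essential spectral radius of $L$ is at most $\liminf r_n^{1/n}$.

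\begin{prop}\label{qc}
The operator $\cL_t$ is bounded on $\Ho_\alpha(V)$. Its spectral radius $\rho$ is positive, and its essential spectral radius is at most $\kappa^{-\alpha}\rho$.
\end{prop}

\begin{proof}
Put $M_n=|\cL_t^nV|_V$, so that $|\cL_t^nu|_V\le M_n|u|_V$. Let $d(w,w')<\delta_1$, and let $g$ be a branch of $f^{-n}$ on $B(w,2\delta)$. By \eqref{koebe} and Lemma~\ref{exp}(b),
\begin{multline*}
\big||g'(w)|_1^tu(g(w))-|g'(w')|_1^tu(g(w'))\big|\\
\preceq|g'(w)|_1^t\,V(g(w))\,\big(\kappa^{-\alpha n}[u]+|u|_V\big)\,d(w,w')^\alpha .
\end{multline*}
Summing over $g$ gives
\begin{equation}\label{DF}
\|\cL_t^nu\|\preceq M_n\big(\kappa^{-\alpha n}\|u\|+|u|_V\big).
\end{equation}
Since $V\in\Ho_\alpha(V)$, it follows that $\rho=\lim M_n^{1/n}$. Also $\rho\ge e^{\Pf(t)}>0$, because $V\succeq|\cdot|^{-t}$.

The functions $\cL_tu/V$ with $\|u\|\le1$ are uniformly bounded and equicontinuous. By \eqref{key}, they tend to zero at infinity, uniformly in $u$. By the Arzel\`a--Ascoli theorem, the image of the unit ball is totally bounded for $|\cdot|_V$. Now Hennion's theorem applies.
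\end{proof}

\section{Conformal measures and equilibrium states}\label{S4}

Let $\gamma>0$. A non-zero Radon measure $m$ on $\J$ is \emph{$(\gamma,t)$-conformal}, or conformal of exponent $t$, if
\[
\int\cL_tu\,dm=\gamma\int u\,dm\qquad\text{for all Borel }u\ge0 .
\]
Equivalently, $m$ does not charge the poles, and $m(f(A))=\gamma\int_A|f'|_1^t\,dm$ whenever $f$ is injective on the Borel set $A$. A change of metric multiplies $m$ by a positive continuous function. The spherical version of $m$ is finite exactly when $\int|z|^{-t}dm<\infty$.

\subsection{The Perron--Frobenius--Ruelle theorem and the spectral gap}

\begin{thm}\label{PFR}
Let $t,s,V,\alpha$ be as in Section~\ref{S3}.
\begin{enumerate}
\item There are an $(e^{\Pf(t)},t)$-conformal measure $m_t$ with $\int V\,dm_t<\infty$, a positive function $h_t\in\Ho_\alpha(V)$ with $\cL_th_t=e^{\Pf(t)}h_t$ and $\int h_t\,dm_t=1$, and a number $\theta<1$ such that
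\begin{equation}\label{gap}
\Big\|e^{-n\Pf(t)}\cL_t^nu-h_t\int u\,dm_t\Big\|\preceq\theta^n\|u\|,\qquad u\in\Ho_\alpha(V).
\end{equation}
\item The function $h_t$ is bounded and tends to zero at infinity. The probability measure $\mu_t=h_tm_t$ is invariant, is carried by $\J_r$, and satisfies $\int|f'|_1^{t-s}d\mu_t<\infty$.
\item Every $(e^{\Pf(t)},t)$-conformal measure is a multiple of $m_t$. In particular, $\mu_t$ does not depend on $s$, $V$ or $\alpha$.
\end{enumerate}
\end{thm}

\begin{proof}
Write $L=\cL_t$. By Proposition~\ref{qc}, the spectrum of $L$ on the circle of radius $\rho$ is a non-empty finite set of eigenvalues, each a pole of the resolvent. If $u\ne0$ is a corresponding eigenfunction, then $L|u|\ge\rho|u|$, and so $(r-L)^{-1}|u|\ge|u|/(r-\rho)$ for $r>\rho$. Hence $\rho$ itself is a pole, say of order $k$. The operator
\[
\Pi=\lim_{r\searrow\rho}(r-\rho)^k(r-L)^{-1}
\]
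is non-zero and positive. It satisfies $L\Pi=\Pi L=\rho\Pi$ and $|\Pi u|\le|u|_V\,\Pi V$. So $h=\Pi V$ is a non-zero, non-negative eigenfunction, and by \eqref{blow} it is positive everywhere.

Fix $w_0\in\J$ and put $m(u)=\Pi u(w_0)$. This is a positive functional, it is continuous for $|\cdot|_V$, and $m(Lu)=\rho\,m(u)$. Its restriction to compactly supported functions is given by a Radon measure, again denoted by $m$, with $\int V\,dm<\infty$. By continuity, $m(u)=\int u\,dm$ whenever $u/V\to0$ at infinity. By \eqref{key}, this applies to all functions in the range of $L$. Let $\chi_j\nearrow1$ be compactly supported Lipschitz cut-off functions. For any $u\in\Ho_\alpha(V)$, dominated convergence gives
\[
\int u\,dm=\lim_j m(\chi_ju)=\lim_j\rho^{-1}\int L(\chi_ju)\,dm=\rho^{-1}\int Lu\,dm=m(u).
\]
So $m$ is non-zero and $(\rho,t)$-conformal. By \eqref{blow} it has full support. In particular $\Pi h(w_0)=\int h\,dm>0$, so $\Pi^2\neq0$. This forces $k=1$.

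Let $Lu=\lambda u$ with $|\lambda|=\rho$ and $u\ne0$. The continuous functions $L|u|\ge\rho|u|$ have the same integral, so they are equal. Therefore $u$ has no zero, by \eqref{blow}. Equality in the triangle inequality gives
\[
\frac{u(z)}{|u(z)|}=\Big(\frac\lambda\rho\Big)^n\frac{u(w_0)}{|u(w_0)|},\qquad z\in f^{-n}(w_0).
\]
By \eqref{blow} there are $z_n\in f^{-n}(w_0)$ with $z_n\to w_0$. Hence $(\lambda/\rho)^n\to1$, and $\lambda=\rho$. The eigenfunction $u-u(w_0)h/h(w_0)$ has a zero, so it vanishes identically. Thus $\rho$ is a simple eigenvalue and is the only point of the spectrum of modulus $\rho$. After normalization, this gives \eqref{gap} with $\rho$ in place of $e^{\Pf(t)}$. Taking $u=|\cdot|^{-t}$ shows that $\rho=e^{\Pf(t)}$, which proves (1).

The bounds on $h_t$ follow from $h_t=\rho^{-1}Lh_t\preceq LV$ and \eqref{key}. Invariance follows from $\int(u\circ f)h_t\,dm_t=\rho^{-1}\int u\,Lh_t\,dm_t$, and then $\mu_t(\J_r)=1$ by Poincar\'e recurrence. Moreover,
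\[
\int|f'|_1^{t-s}d\mu_t=\rho^{-1}\int\cL_sh_t\,dm_t\preceq\int V\,dm_t<\infty .
\]

Let $m'$ be $(\rho,t)$-conformal. For compactly supported Lipschitz $u\ge0$, Fatou's lemma and \eqref{gap} give
\[
\int u\,dm'=\int\rho^{-n}L^nu\,dm'\ge c\int u\,dm_t,\qquad\text{where } c=\int h_t\,dm' .
\]
So $c<\infty$, and $m'-c\,m_t$ is a non-negative measure for which $h_t$ has integral zero. Hence $m'=c\,m_t$.
\end{proof}

The next statement holds for all $t$, including $t=\Theta$. Its proof follows the Patterson--Sullivan method; compare Sarig's treatment of recurrent potentials \cite{Sa}. Put $\cG_\gamma u=\sum_{n\ge0}\gamma^{-n}\cL_t^nu$. By Lemma~\ref{harnack}, either $\cG_\gamma u$ is locally bounded for every test function $u$, or $\cG_\gamma u\equiv\infty$ for every test function $u$. In the second case we say that $\cG_\gamma$ \emph{diverges}. It does not diverge when $\gamma>e^{\Pf(t)}$.

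\begin{prop}\label{conf}
Let $t>0$. If a $(\gamma,t)$-conformal measure exists, then $\gamma\ge e^{\Pf(t)}$. There is a $(\gamma,t)$-conformal measure that charges $\J_r$ if and only if $\gamma=e^{\Pf(t)}<\infty$ and $\cG_\gamma$ diverges.
\end{prop}

\begin{proof}
Let $m$ be $(\gamma,t)$-conformal, and let $E$ be compact with $m(E)>0$. For a test function $u$ and $w\in E$, Lemma~\ref{harnack} gives
\[
\cL_t^nu(w)\preceq\int\cL_t^{n+N}u\,dm\preceq\gamma^n .
\]
So $\gamma\ge e^{\Pf(t)}$. If $\cG_\gamma$ does not diverge, then for every compact $E$,
\[
\sum_n m(E\cap f^{-n}(E))=\int_E\cG_\gamma\one_E\,dm<\infty ,
\]
and $m(\J_r)=0$ by the Borel--Cantelli lemma. This proves necessity.

Now let $\gamma=e^{\Pf(t)}<\infty$ and assume that $\cG_\gamma$ diverges. Fix $w\in\J$ and a continuous test function $u$. For $\gamma<r<2\gamma$, define measures $m_r$ by $\int v\,dm_r=\cG_rv(w)/\cG_ru(w)$. By Lemma~\ref{harnack} they are uniformly bounded on compact sets, and they satisfy $\cL_t^*m_r\le rm_r$. Let $m$ be a vague limit as $r\searrow\gamma$. Then $\int u\,dm=1$. Since $\cL_tv$ is lower semicontinuous for continuous $v\ge0$, the measure $\nu=\gamma m-\cL_t^*m$ is non-negative. Telescoping gives $\int\cG_\gamma u\,d\nu\le\gamma$. So $\nu=0$, and $m$ is conformal.

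Suppose that $m(\J_r)=0$. Let $E$ be the support of $u$, and let $A$ be the set of points of $E$ that never return to $E$. Almost every point of $E$ has a last visit to $E$, so
\[
m(E)=\sum_n m(E\cap f^{-n}(A))=\int_A\cG_\gamma\one_E\,dm\in\{0,\infty\}.
\]
This is impossible, since $0<m(E)<\infty$.
\end{proof}

\subsection{Variational principle}
For an invariant probability measure $\nu$ on $\J$, let ${\rm h}(\nu)$ be its entropy and $\chi(\nu)=\int\ell\,d\nu\in[\log\kappa,\infty]$ its Lyapunov exponent. We call $\nu$ an \emph{equilibrium state} for $t$ if $\chi(\nu)<\infty$ and ${\rm h}(\nu)-t\chi(\nu)=\Pf(t)$.

\begin{lem}\label{ent}
Let $W:\J\to(0,\infty)$ be a Borel function with $\cL_tW\le\gamma W$, and put $Qu=\cL_t(Wu)/(\gamma W)$. If $\nu$ is an invariant probability measure with $\chi(\nu)<\infty$, then
\[
{\rm h}(\nu)-t\chi(\nu)\le\log\gamma .
\]
Equality holds if and only if $Q^*\nu=\nu$. In that case $\cL_tW=\gamma W$ holds $\nu$-almost everywhere.
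\end{lem}

\begin{proof}
We first construct a generator, following Ma\~n\'e \cite{Ma}. Put $k(z)=\lfloor\log^+|z|\rfloor$ and $n(z)=\lceil\ell^+(z)\rceil$. Divide each set $\{k=k_0,\ n=n_0\}$ into at most $Ce^{2n_0}$ Borel sets of diameter less than $\delta_1e^{-n_0}/4$. The function $n$ is $\nu$-integrable. By \eqref{EL} and invariance, so is $\log(1+k)$. Hence the resulting partition $\mathcal A$ has finite entropy.

By Koebe's $\frac14$-theorem, the atom containing $z$ lies in $g(B(f(z),\delta_1))$, where $g$ is the branch of $f^{-1}$ with $g(f(z))=z$. So $f$ is injective on atoms. By induction, if $z$ and $z'$ have the same $\mathcal A$-itinerary, then for every $n$ the branch of $f^{-n}$ on $B(f^n(z),\delta_1)$ which sends $f^n(z)$ to $z$ also sends $f^n(z')$ to $z'$. Lemma~\ref{exp}(b) then gives $z=z'$. Thus $\mathcal A$ is a one-sided generator, and
\[
{\rm h}(\nu)=-\int\log p\,d\nu ,
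\]
where $p(z)$ is the conditional $\nu$-probability of $z$ in the fiber $f^{-1}(f(z))$.

Put $q(z)=|f'(z)|_1^{-t}W(z)/(\gamma W(f(z)))$. Its sum over each fiber is at most $1$. In particular, the coboundary $\log W-\log W\circ f$ is bounded above by the integrable function $t\ell+\log\gamma$. Truncating $\log W$ shows that this coboundary is integrable and has integral zero. Therefore
\[
{\rm h}(\nu)-t\chi(\nu)-\log\gamma=\int\log\frac qp\,d\nu\le\int\Big(\frac qp-1\Big)d\nu\le0 .
\]
Equality holds if and only if $q$ gives the conditional probabilities on almost every fiber, that is, if and only if $Q^*\nu=\nu$.
\end{proof}

\begin{thm}\label{VP}
If $t>\Theta$, then $\Pf(t)=\max\{{\rm h}(\nu)-t\chi(\nu):\chi(\nu)<\infty\}$, and $\mu_t$ is the only equilibrium state.
\end{thm}

\begin{proof}
Apply Lemma~\ref{ent} with $W=h_t$ and $\gamma=e^{\Pf(t)}$. We have $Q^*\mu_t=\mu_t$, and $\chi(\mu_t)<\infty$ by Theorem~\ref{PFR}(2). Suppose that $Q^*\nu=\nu$. For bounded Lipschitz $u$, \eqref{gap} shows that $Q^nu\to\int u\,d\mu_t$ pointwise, and $|Q^nu|\le\sup|u|$. Hence $\nu=\mu_t$.
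\end{proof}

\subsection{Analyticity and stochastic laws}
Keep $t,s,V,\alpha$ fixed, and let $0<\delta'\le\delta_1$. Let $\cM$ be the Banach space of functions $\psi:f^{-1}(\J)\to\C$ such that, for some $C$,
\[
|\psi|\le C(\ell+\log C_0+1)\qquad\text{and}\qquad|\psi(g(w))-\psi(g(w'))|\le C\,d(w,w')^\alpha
\]
for all $w,w'\in\J$ with $d(w,w')<\delta'$ and all branches $g$ of $f^{-1}$ on $B(w,2\delta)$. The norm is the least such $C$. This space contains $\ell$ and the space $\Ho_\alpha(\one)$ of bounded H\"older functions. Put $\cL_{t,\psi}u=\cL_t(e^\psi u)$.

\begin{lem}\label{pert}
For $\psi$ near $0$ in $\cM$ there are a number $\rho(\psi)$ and a rank one projection $\Pi_\psi$ of $\Ho_\alpha(V)$, both holomorphic in $\psi$, such that
\[
\cL_{t,\psi}^n=\rho(\psi)^n\big(\Pi_\psi+O(\theta_1^n)\big)
\]
with a fixed $\theta_1<1$. The derivative of $\log\rho$ at $0$ is $\psi\mapsto\int\psi\,d\mu_t$. If $v$ is a fixed Lipschitz test function, $w\in\J$ is fixed, and $\psi$ is real and small, then $\log\rho(\psi)=\lim\frac1n\log\cL_{t,\psi}^nv(w)$.
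\end{lem}

\begin{proof}
If $\|\psi\|_\cM<t-s$, the weights $|f'|_1^{-t}e^\psi$ are $\preceq|f'|_1^{-s}$ in modulus. Their values at $g(w)$ and $g(w')$ have ratio $1+O(d(w,w')^\alpha)$. As in the proof of \eqref{DF}, the operators $\cL_{t,\psi}$ are therefore uniformly bounded on $\Ho_\alpha(V)$.

Each function $\psi\mapsto\cL_{t,\psi}u(w)$ is holomorphic. Since the norm is defined through point evaluations, Cauchy's estimates show that $\psi\mapsto\cL_{t,\psi}$ is holomorphic in the operator norm. The first two assertions now follow from \eqref{gap} and the perturbation theory of a simple isolated eigenvalue \cite{Ka}. The last one holds because $\Pi_\psi v(w)$ is close to $h_t(w)\int v\,dm_t>0$.
\end{proof}

\begin{thm}\label{stoch}
The pressure is real analytic on $(\Theta,\infty)$, with $\Pf'(t)=-\chi(\mu_t)\le-\log\kappa$. For $t>\Theta$ the following hold.
\begin{enumerate}
\item If $\phi\in\Ho_\alpha(\one)$ and $\int|\psi|V\,dm_t<\infty$, for instance if $\psi$ is bounded, then
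\[
\Big|\int\phi\cdot\psi\circ f^n\,d\mu_t-\int\phi\,d\mu_t\int\psi\,d\mu_t\Big|\preceq\theta^n\|\phi\|_{\Ho_\alpha(\one)}\int|\psi|V\,dm_t .
\]
In particular, $\mu_t$ is mixing.
\item If $\psi\in\cM$ is real, then $n^{-1/2}\big(\sum_{j<n}\psi\circ f^j-n\int\psi\,d\mu_t\big)$ converges in distribution, with respect to $\mu_t$, to a centered and possibly degenerate normal law.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemmas~\ref{harnack} and~\ref{pert}, $\Pf(t+\tau)=\log\rho(-\tau\ell)$ for small real $\tau$. This gives the assertions on the pressure. For (1), apply \eqref{gap} to $\phi h_t$. For (2) we use Nagaev's method (see \cite{HH}). The characteristic function of $\sum_{j<n}\psi\circ f^j$ at a small $\tau$ is
\[
e^{-n\Pf(t)}\int\cL_{t,i\tau\psi}^nh_t\,dm_t=\big(e^{-\Pf(t)}\rho(i\tau\psi)\big)^n\big(1+O(\tau)+O(\theta_1^n)\big).
\]
Expand $\log\rho(i\tau\psi)$ to second order, put $\tau=y/\sqrt n$, and apply L\'evy's continuity theorem.
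\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
For $t>\Theta$, combine Theorems~\ref{PFR}, \ref{VP} and~\ref{stoch} with Proposition~\ref{conf}. For $t<\Theta$, use Propositions~\ref{gauge} and~\ref{conf}.
\end{proof}

\section{The transition parameter of an entire function}\label{S5}

In this section $f$ is entire, and we prove Theorem~\ref{B}.

\begin{prop}\label{edim}
$\Theta=\edim(f)$.
\end{prop}

\begin{proof}
Let $t>\Theta$. By \eqref{key}, there is $R$ such that $\cL_tV\le V/2$ on $\J\cap\{|w|\ge R\}$. Let $X\subset\{|z|\ge eR\}$ be a hyperbolic set, and cover it by finitely many balls $B(w_i,\delta_1)$ with $w_i\in X$. Their pullbacks by $f^n$ along orbits in $X$ cover $X$. The corresponding backward orbits of the $w_i$ stay within distance $\delta$ of $X$, hence in a compact subset of $\{|z|\ge R\}$. So the sum of the $t$-th powers of the diameters of these pullbacks is $\preceq2^{-n}$. Thus $\edim(f)\le\Theta$.

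Conversely, let $t>\edim(f)$. Fix $R$ such that all hyperbolic sets in $\{|z|\ge R\}$ have dimension less than $t$. We must show that $\Pf(t)<\infty$. Let $L\ge\log R+3$ be large, and put $A=\{z:|\log|z|-L|\le1\}$. By Lemma~\ref{exp}(a), we may assume that all branches $g$ of all $f^{-n}$, $n\ge1$, satisfy $|g'|_1\le1/100$ on $\{\log|w|\ge L-2\}$. By the \emph{weight} of a point $z\in f^{-n}(w)$ we mean $|(f^n)'(z)|_1^{-t}$.

\smallskip
\emph{Step 1. For $w\in A$ and $n\ge1$, let $Y_n(w)$ be the total weight of the points $z\in A\cap f^{-n}(w)$ with $|f^j(z)|\ge eR$ for $0\le j\le n$. Then $Y_n(w)$ is bounded, uniformly in $n$ and $w$.}

The points lying in some ball $B(a,1/4)$, with $a\in A$, carry a fixed fraction of $Y_n(w)$. Continue the corresponding branches along a path in $A$ of length at most $4$ from $w$ to $a$, and then over $B(a,1)$. The preimages move by at most $1/20$. We obtain distinct branches $g_i:B(a,1)\to B(a,1/2)$ of $f^{-n}$ with $\sum_i\inf|g_i'|_1^t\succeq Y_n(w)$, and all the sets $f^j(g_i(B(a,1)))$, $0\le j\le n$, lie in $\{|z|\ge R\}$. If this sum exceeded $1$, the $g_i$ would generate an iterated function system whose limit set has dimension at least $t$. The orbit of that limit set would be a hyperbolic set in $\{|z|\ge R\}$, contrary to the choice of $R$.

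\smallskip
\emph{Step 2. For every $M\ge L+1$ there is $N$ with the following property. Each $\zeta$ with $L-1\le\log|\zeta|\le M$ has a preimage $z\in A\cap f^{-N}(\zeta)$ such that $L-1\le\log|f^j(z)|\le M$ for $0\le j\le N$.}

Fix a branch $\Phi$ of $\log\circ f^{-1}\circ\exp$ on $\{\re\xi>\log R_0\}$. Write $\zeta=e^{x+iy}$ with $|y|\le\pi$. By Lemma~\ref{exp}(a), $\re\Phi(x+iy)\le C+2\pi\log x\le x-2$, provided $L$ is large. The sequence $\re\Phi(x+iy+2\pi ik)$, $k\ge0$, tends to $\infty$ with steps smaller than $1$. So $\zeta$ has a preimage $\zeta'$ with $\big|\log|\zeta'|-\max(L,x-2)\big|\le1$. Repeating this $N=\lceil M\rceil$ times proves the claim. By compactness, the weight of $z$ is bounded below in terms of $M$.

\smallskip
\emph{Step 3. Conclusion.} By the maximum principle, the bounded components of $\C\setminus\K$ lie in the Fatou set. So every $w\in\J$ can be joined in $\C\setminus\K$ to a point $w^*\in A$. For $|w|\le e^L$ use finitely many fixed paths together with segments in $\delta$-balls, and for $|w|>e^L$ use a radial segment. Put $E=\J\cap\overline\D_{R'}$. For $w\in E$, continuation along these paths moves all preimages by at most $D+2\pi\log\log R'$, where $D$ does not depend on $R'$. Fix $R'$ so large that $\log R'-D-2\pi\log\log R'\ge L$.

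For $w\in E$, let $F_n(w)$ be the total weight of the points $z\in E\cap f^{-n}(w)$ with $f^j(z)\notin E$ for $0<j<n$. The function $\cL_t\one_E$ is bounded, because $f$ has bounded valence on $E$. So $F_1$ is bounded.

Let $n\ge2$. The points $\zeta=f(z)$ lie in the compact set $f(E)$. Continuation from $w$ to $w^*$ sends them injectively, with comparable weights, to points $\zeta^*\in f^{-(n-1)}(w^*)$. These satisfy $\log|f^j(\zeta^*)|\ge L$ for $0\le j<n-1$, and $\log|\zeta^*|\le M$ with $M$ independent of $n$ and $w$. Steps 1 and 2 now give
\[
F_n(w)\preceq\sup\cL_t\one_E\cdot Y_{n-1+N}(w^*)\preceq1 .
\]
So $F_n\le C$ for all $n$. Cutting orbits at their visits to $E$, we get $\cL_t^n\one_E\le(1+C)^n$ on $E$. By Lemma~\ref{harnack}, $\Pf(t)<\infty$.
\end{proof}

We now recall the definitions of \cite{MU20}. An entire function belongs to $\cD$ if $S(f)\subset\D_1$, the set $\{|f|>1\}$ has finitely many components, and their closures avoid $\overline\D_1$. In addition, the conformal map $\ph$ from $\cH$ onto each of these tracts, with $f\circ\ph=\exp$, must satisfy
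\begin{equation}\label{reg}
|\ph(\xi)|\asymp|\ph(\xi')|\quad\text{for large $\xi,\xi'\in\cH$ with }|\xi|\asymp|\xi'| .
\end{equation}
For such functions we take $\K=\overline\D_1$. A change of variables and \eqref{reg} put the function $b_\infty$ of a tract into the form
\[
b_\infty(t)=\limsup_{T\to\infty}\frac1{\log T}\log\int_{T\le|y|\le2T}\Big|\frac{\ph'}{\ph}(1+iy)\Big|^t\,dy .
\]
The number $\Theta_f$ is the maximum, over all tracts, of $\inf\{t>0:b_\infty(t)\le0\}$.

\begin{proof}[Proof of Theorem~\ref{B}]
The first assertion is Proposition~\ref{edim}. Let $f\in\cD$, let $s>\Theta$, and let $V$ be an $s$-gauge. For $w\in\J$ put $z=\ph(\log w)$, with the principal branch of the logarithm. Koebe's theorem, applied to $1/\ph$, gives
\[
V(w)\succeq|f'(z)|_1^{-s}|z|^{-s}=|(1/\ph)'(\log w)|^s\succeq(\log|w|)^{-3s}.
\]
It also gives $\log|\ph(\xi)|\preceq\log(2+|\xi|)$ on vertical lines. Since $\cL_sV$ is finite, bounded distortion shows that the integral defining $b_\infty(s)$ is $\preceq(\log T)^{3s}$. So $b_\infty(s)\le0$ for each tract, and $\Theta_f\le\Theta$.

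If $f$ has negative spectrum, then $\cL_s\one$ is bounded for all $s>\Theta_f$, by \cite{MU20}. Thus $\one$ is an $s$-gauge, and $\Theta\le\Theta_f$.
\end{proof}

\section{Bowen's formula and analytic families}\label{S6}

Theorems~\ref{BKZ}, \ref{PFR} and~\ref{stoch} immediately give the following.

\begin{cor}\label{bowen}
The pressure has a zero in $(\Theta,\infty)$ if and only if $\HypDim(f)>\Theta$. This zero is then simple and equals $\HypDim(f)$. For this exponent $t$, the set $\J_r$ carries a $(1,t)$-conformal measure and an equivalent mixing invariant probability measure.
\end{cor}

Let $(f_\lambda)$ be a family of hyperbolic functions, with $\lambda$ in an open subset of $\C^N$, such that $(\lambda,z)\mapsto f_\lambda(z)\in\hat\C$ is holomorphic. We call the family \emph{stable} if each parameter $\lambda_0$ has a neighborhood in which the following hold.
\begin{enumerate}
\item A fixed compact set $\K$ contains $S(f_\lambda)\cup f_\lambda(\K)$, and a fixed neighborhood of $\K$ lies in the Fatou set of every $f_\lambda$.
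\item There is a holomorphic motion $\iota_\lambda$ of the Julia set of $f_{\lambda_0}$ onto that of $f_\lambda$, fixing $\infty$, with $\iota_\lambda\circ f_{\lambda_0}=f_\lambda\circ\iota_\lambda$.
\end{enumerate}
The standard examples are the hyperbolic parameters of a family $\lambda f$ with $f$ entire, and those of an Eremenko--Lyubich parameter space (see \cite{EL,Re09}).

\begin{proof}[Proof of Theorem~\ref{D}]
We may assume that $\lambda_0=0$ and $0\in\K$. Put $f=f_0$, and suppose that $t_0=\HypDim(f)>\Theta(f)$. By (1), the constants $\delta$ and $C_0$ can be chosen independent of $\lambda$.

For distinct $w,w'\in\J$, the function $\lambda\mapsto\iota_\lambda(w')/\iota_\lambda(w)$ omits $0$, $1$ and $\infty$. By the Schwarz--Pick lemma, there are $r,\delta'>0$ such that
\[
d(\iota_\lambda(w),\iota_\lambda(w'))\le C\,d(w,w')^{1/2}<\delta\qquad\text{if $|\lambda|<2r$ and $d(w,w')<\delta'$.}
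\]
Let $z=g(w)$ and $z'=g(w')$, where $g$ is a branch of $f^{-1}$. By continuity in $\lambda$, the points $\iota_\lambda(z)$ and $\iota_\lambda(z')$ belong to the same branch of $f_\lambda^{-1}$ on $B(\iota_\lambda(w),2\delta)$. Put $\ell_\lambda(z)=\log|f_\lambda'(\iota_\lambda(z))|_1$. Then \eqref{koebe} gives
\[
\ell_\lambda(z)\ge-\log C_0,\qquad|\ell_\lambda(z)-\ell_\lambda(z')|\preceq d(w,w')^{1/2}.
\]
We can write $\ell_\lambda(z)-\ell(z)=\re H_\lambda(z)$, where $H_\lambda(z)$ is holomorphic in $\lambda$ and $H_0=0$. For $|\lambda|<r$, the Borel--Carath\'eodory inequality yields
\[
|H_\lambda(z)|\le2(\ell(z)+\log C_0),\qquad|H_\lambda(z)-H_\lambda(z')|\preceq d(w,w')^{1/2}.
\]
So $\lambda\mapsto H_\lambda$ is a bounded, hence holomorphic, map into $\cM$, with $\alpha=1/2$. Consequently
\[
\psi(t,\lambda)=t_0\ell-t\ell_\lambda=(t_0-t)\ell-t\re H_\lambda
\]
is a real analytic map into $\cM$ that vanishes at $(t_0,0)$.

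The homeomorphism $\iota_\lambda$ conjugates $\cL_{t_0,\psi(t,\lambda)}$ to the operator $\cL_t$ of $f_\lambda$, and it preserves the class of test functions. By Lemmas~\ref{harnack} and~\ref{pert}, the pressure of $f_\lambda$ at $t$ equals $\log\rho(\psi(t,\lambda))$ for $(t,\lambda)$ near $(t_0,0)$. It is thus finite and real analytic there. The Implicit Function Theorem and Corollary~\ref{bowen} complete the proof.
\end{proof}

\section{Functions without negative spectrum}\label{S7}

We now prove Theorem~\ref{C}. The tract will be a half-plane with a sparse sequence of large bulbs attached to it. Bulbs of a first kind make $\cL_t\one$ diverge. Bulbs of a second kind come in clusters, which carry hyperbolic sets near infinity and determine $\Theta$.

\subsection{The tract}
The parameters are real numbers $X_j$ and integers $N_j\ge0$, for $j\ge1$. For $k=(j,l)$ with $0\le l\le N_j$, put $y_k=100^le^{X_j}$ and
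\[
(b_k,\ep_k)=\Big(1,\frac1{4j^2}\Big)\ \text{ if }l=0,\qquad(b_k,\ep_k)=\Big(X_j,\frac1{4j^2N_j}\Big)\ \text{ if }l\ge1 .
\]
We always assume that $X_1$ exceeds a suitable absolute constant and that $y_{(j+1,0)}\ge100\,y_{(j,N_j)}$. Then consecutive $y_k$ have ratio at least $100$, and we have $1\le b_k\le y_k^{1/4}$ and $\sum\ep_k<1$. Unless stated otherwise, implied constants do not depend on the parameters. Put
\[
a_k=\frac{b_ky_k}{100},\qquad c_k=iy_k-b_k,\qquad D_k=\{\zeta\in\cH:|\zeta-iy_k|<y_k/2\},
\]
and define
\[
\ph(\zeta)=\zeta\Big(1-\sum_k\frac{a_k}{c_k(\zeta-c_k)}\Big),\qquad\zeta\in\cH .
\]

\begin{lem}\label{univ}
The map $\ph$ is univalent, and $|\ph(\zeta)/\zeta-1|\le1/50$. Outside the sets $D_k$ we have $|\ph'-1|\le1/2$. On $D_k$,
\begin{equation}\label{loc}
\frac{\ph(\zeta)}\zeta=1-\frac{a_k}{c_k(\zeta-c_k)}+O(y_k^{-3/4}),\qquad\ph'(\zeta)=1+\frac{a_k}{(\zeta-c_k)^2}+O(y_k^{-3/4}).
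\end{equation}
\end{lem}

\begin{proof}
The sets $D_k$ are disjoint. We have $|\zeta-c_k|\ge b_k$ on $\cH$, and $|\zeta-c_k|\ge y_k/2$ outside $D_k$. On $D_k$ we have $|\zeta-c_{k'}|\ge\max(y_k,y_{k'})/3$ for $k'\ne k$. All the estimates follow from these bounds and from the identity
\[
\frac{\ph(\zeta)-\ph(\zeta')}{\zeta-\zeta'}=1+\sum_kT_k,\qquad T_k=\frac{a_k}{(\zeta-c_k)(\zeta'-c_k)} .
\]
It remains to show that this quotient never vanishes. If one of the two points lies outside $D_k$, then $|T_k|\le1/50$. If both do, then $|T_k|\le y_k^{-3/4}$. So $\sum|T_k|<1$, unless both points lie in the same $D_k$.

In that case $\sum_{k'\ne k}|T_{k'}|\preceq y_k^{-3/4}$. Put $p=\zeta-c_k$ and $q=\zeta'-c_k$, and assume that $|p|\le|q|$. If $|p|^2\ge2a_k$, then $|1+T_k|\ge1/2$. Otherwise, since $\re p\ge b_k$ and $\re(a_k/q)>0$,
\[
|1+T_k|=\frac{|p+a_k/q|}{|p|}\ge\frac{b_k}{\sqrt{2a_k}}\ge y_k^{-1/2}.
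\]
In both cases $1+T_k$ dominates the remaining terms.
\end{proof}

\subsection{The entire function}
We approximate by a Cauchy integral, in the spirit of Rempe-Gillen \cite{Re14}. The damping factor $G$ below is chosen so that it is not too small near the bulbs.

\begin{lem}\label{approx}
For every $R\ge4$ there are an entire function $f\in\cD$ of order one and a univalent map $\beta:\{\re\xi>-1\}\to\cH$ with the following properties. The set $\{|f|>1/e\}$ is the image of $R\,\ph\circ\beta$, it lies in $\{|z|>R\}$, and $f(R\,\ph(\beta(\xi)))=e^\xi$. We have $|\beta'|\asymp1$, and $\beta'(\xi)\to1$ as $\re\xi\to\infty$, uniformly in all parameters. Finally, $\zeta=\beta(\xi)$ satisfies
\begin{equation}\label{beta}
\re\zeta\ge\re\xi+2,\qquad|\im\zeta-\im\xi|\le4,\qquad|\zeta-\xi|\preceq\log\frac{2+|\xi-iy_k|}{\ep_k}\quad\text{for all }k .
\end{equation}
\end{lem}

\begin{proof}
Put $G(\zeta)=\sum_k\ep_k/(\zeta-iy_k)$. This function has positive real part on $\cH$, and $|G'|\le\re G/\re\zeta$. For $\re\zeta\ge1$ and every $k$,
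\begin{equation}\label{G}
\ep_k|\zeta-iy_k|^{-2}\le|G(\zeta)|\le1 .
\end{equation}
Let $E(\zeta)=e^\zeta G(\zeta)^2$, and let $S_n$ be the square $[1,2]\times[n,n+1]$. Minkowski's inequality in $\ell^2(\Z)$ gives $\sum_n\sup_{S_n}|E|\preceq1$.

Fix a smooth function $\eta:\R\to[0,1]$ which equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Define $F_0(\ph(\zeta))=\eta(\re\zeta)E(\zeta)$, and put $F_0=0$ outside $\ph(\cH)$. This function is smooth on $\C$, and $\bar\partial F_0$ is supported in $\bigcup_n\ph(S_n)$. By Koebe's theorem, for every $z\in\C$,
\[
\int_{\ph(S_n)}\frac{|\bar\partial F_0(z')|}{|z-z'|}\,dA(z')\preceq\frac{\sup_{S_n}|E|}{\inf_{S_n}|\ph'|}\sqrt{{\rm area}\,\ph(S_n)}\preceq\sup_{S_n}|E| .
\]
So the Cauchy transform of $\bar\partial F_0$ is bounded by an absolute constant. Subtracting it from $F_0$, we obtain an entire function $F$ with
\[
F\circ\ph=E+O(1)\ \text{ on }\{\re\zeta\ge2\},\qquad F=O(1)\ \text{ outside }\ph(\{\re\zeta\ge2\}).
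\]

Write $E=e^\sigma$, where $\sigma(\zeta)=\zeta+2\log G(\zeta)$. Then $|\sigma'-1|\le2/\re\zeta$, and $\re\sigma\le\re\zeta$ for $\re\zeta\ge1$. Hence $\sigma$ is bi-Lipschitz on $\{\re\zeta\ge4\}$, and the image of this half-plane contains $\{\re\xi>4\}$. For a large absolute constant $x_1$ we can therefore write
\[
F\circ\ph\circ\sigma^{-1}(\xi)=e^{\xi+\omega(\xi)},\qquad|\omega|+|\omega'|\le Ce^{-\re\xi}\le\tfrac12,\qquad\re\xi>x_1 .
\]
The map ${\rm id}+\omega$ is univalent there, and its image contains $\{\re\xi>x_1+1\}$. With $x_0=x_1+3$, put
\[
\beta(\xi)=\sigma^{-1}\circ({\rm id}+\omega)^{-1}(\xi+x_0),\qquad f(z)=e^{-x_0}F(z/R).
\]
If $|F(z)|>e^{x_0-1}$, then $z=\ph(\zeta)$ with $\re\zeta\ge\re\sigma(\zeta)>x_1+1$. This proves the description of $\{|f|>1/e\}$, and it follows that $S(f)\subset\overline\D_{1/e}$. The assertions on $\beta'$ follow from the bounds on $\sigma'$ and $\omega'$.

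We have $|\zeta+2\log G(\zeta)-\xi-x_0|\le1/2$ for $\zeta=\beta(\xi)$. Together with \eqref{G} and $|\arg G|<\pi/2$, this gives \eqref{beta}. Finally, $|\ph(\beta(\xi))|\asymp2+|\xi|$, with constants that may depend on the parameters. Hence \eqref{reg} holds and $f$ has order one.
\end{proof}

\subsection{Proof of Theorem~\ref{C}}
Let $w\in\J$ and $x=\log|w|\ge\log R$. The preimages of $w$ are the points $z=R\,\ph(\zeta)$, where $\zeta=\beta(x+iy)$ and $y\in\arg w+2\pi\Z$. By Lemmas~\ref{univ} and~\ref{approx},
\begin{equation}\label{star}
|f'(z)|_1^{-1}=\Big|\beta'(x+iy)\frac{\ph'(\zeta)}{\ph(\zeta)}\Big|\preceq\frac1{x+|y|}+\sum_k\frac{b_k\one_{D_k}(\zeta)}{(x+b_k+|y-y_k|)^2}.
\end{equation}
This bound holds for all $x\ge1$ and $y\in\R$, and at most one term of the sum is non-zero. If $\zeta\in D_k$ with $k=(j,l)$, then $z$ lies in the annulus
\[
A_j=\{Re^{X_j}/4\le|z|\le2R\,100^{N_j}e^{X_j}\}.
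\]
These annuli are pairwise disjoint.

\smallskip
\emph{Divergence of $\cL_t\one$.} Fix $w$, take $k=(j,0)$, and choose the preimage with $|y-y_k|\le\pi$. By \eqref{beta}, $|\zeta-c_k|\le C_w\log(2j)$. So for large $j$ we have $z\in A_j$, and \eqref{loc} gives $|f'(z)|_1\le C_w'\log^2(2j)$. Hence $\cL_t\one(w)=\infty$ for all $t>0$. We also see that $A_j$ meets $\J$ for all large $j$.

\smallskip
\emph{The integral means.} For $t=1$, \eqref{star} shows that the integral defining $b_\infty$ is bounded in $T$. So $b_\infty(1)\le0$. For large negative $y$, the point $\zeta$ lies in no $D_k$, and the integrand is comparable to $|y|^{-t}$. So $b_\infty(t)\ge1-t$. Hence $\Theta_f=1$, and $\Theta\ge1$ by Theorem~\ref{B}.

\smallskip
\emph{The case $\vartheta=1$.} Take $N_j=0$ and $X_j=2^{j-1}X_1$. For $s>1$, put $W(z)=(\log|z|)^{1-s}$. By \eqref{star},
\[
\cL_sW(w)\preceq x^{1-s}+x^{1-2s}\sum_jX_j^{1-s}\preceq W(w).
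\]
Proposition~\ref{gauge} gives $\Theta=1$.

\smallskip
\emph{The case $1<\vartheta<2$.} From now on $t=\vartheta$. Put
\[
I=\frac1{2\pi}\int_\R\frac{dv}{|p(100p+i)|^t}\quad\text{with }p=2+iv,\qquad N_j=\Big\lfloor\frac{(1-2^{-j})X_j^{t-1}}{I}\Big\rfloor .
\]
Let $K_j=\cL_t\one_{A_j}$, and let $K_0$ be the sum of $|f'(z)|_1^{-t}$ over the preimages that lie in no $A_j$. When \eqref{star} is raised to the power $t$ and summed over $y$, the first term contributes $\preceq x^{1-t}$ and the index $k$ contributes $\preceq b_k^t(x+b_k)^{1-2t}$. So there is $C_1\ge1$, depending only on $t$, such that
\begin{equation}\label{K}
K_0(w)\le C_1x^{1-t},\qquad K_j(w)\le C_1\min(1,X_j/x)^{t-1}.
\end{equation}

We claim that, for fixed $j$ and $R$,
\begin{equation}\label{Kj}
K_j(w)\longrightarrow1-2^{-j}\qquad\text{as }X_j\to\infty,
\end{equation}
uniformly in $w\in A_j\cap\J$ and in the choice of the other $X_i$. Indeed, $N_j=o(X_j)$ because $t<2$, and so $x/X_j\to1$. Fix $Y>1$. By \eqref{star}, the preimages in $A_j$ with $|y-y_k|>YX_j$ for all $k=(j,l)$, $l\ge1$, contribute $\preceq X_j^{1-t}+Y^{1-2t}$.

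For the other preimages, write $y=y_k+vX_j$ with $|v|\le Y$. By \eqref{beta}, $\zeta=x+iy+O(\log X_j)$, so that $(\zeta-c_k)/X_j\to p=2+iv$. Then \eqref{loc} and $\beta'\to1$ give
\[
|f'(z)|_1^{-1}=\frac{1+o(1)}{X_j\,|p(100p+i)|}.
\]
For each of the $N_j$ indices $k$, the values of $v$ are spaced $2\pi/X_j$ apart. So these preimages give Riemann sums, and their total contribution tends to
\[
\frac{1-2^{-j}}{2\pi I}\int_{-Y}^Y\frac{dv}{|p(100p+i)|^t}.
\]
Letting $Y\to\infty$ proves \eqref{Kj}.

We now choose the parameters. Put $v_1=1/(8C_1)$ and $v_{j+1}=2^{-j}v_j/(8C_1)$. Then
\[
C_1\sum_jv_j\le\tfrac14,\qquad C_1\sum_{i>j}v_i\le2^{-j-2}v_j .
\]
Fix $R\ge4$ with $C_1(\log R)^{1-t}\le1/4$. Then choose the $X_j$ inductively so large that $|K_j-(1-2^{-j})|\le2^{-j-2}$ on $A_j\cap\J$, and
\[
C_1X_j^{1-t}+C_1\sum_{i<j}v_i(X_i/X_j)^{t-1}\le2^{-j-2}v_j .
\]
Define $W=v_j$ on $A_j$. On the rest of $\J$, put
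\[
W(w)=2C_1\Big(x^{1-t}+\sum_jv_j\min(1,X_j/x)^{t-1}\Big).
\]
Then $W\le1$, and so $\cL_tW\le K_0+\sum_jv_jK_j$. Outside the annuli, \eqref{K} gives $\cL_tW\le W/2$. On $A_j$ we have $x\ge X_j$, and therefore
\[
\cL_tW\le(1-2^{-j}+3\cdot2^{-j-2})\,v_j=(1-2^{-j-2})\,W .
\]
So $W-\cL_tW$ has a positive lower bound on every compact subset of $\J$. For any test function $u$, it follows that
\[
\sum_{n\ge0}\cL_t^nu\le C_u\sum_{n\ge0}\cL_t^n(W-\cL_tW)\le C_uW .
\]
Hence $\Pf(t)\le0$, and $\cG_1$ does not diverge. On the other hand, $\cL_t^n\one_{A_j}\ge(1-2^{1-j})^n$ on $A_j\cap\J$, and this set is non-empty for all large $j$. Thus $\Pf(t)=0$.

By Proposition~\ref{conf}, no conformal measure of exponent $t$ charges $\J_r$. Since $\cL_tW<W$ everywhere, Lemma~\ref{ent} shows that there is no equilibrium state. Finally, $\Theta\le\vartheta$ because $\Pf(\vartheta)$ is finite, and $\Theta\ge\vartheta$ by Theorem~\ref{A}. \qed

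\medskip
Every hyperbolic entire function has hyperbolic dimension larger than $1$ \cite{BKZ09}. So Corollary~\ref{bowen} applies to the example with $\vartheta=1$. Its radial Julia set carries a conformal measure of exponent $\HypDim(f)$ and an equivalent exponentially mixing invariant measure, although $\cL_t\one$ diverges for every $t$.

\end{document}
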